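\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\St}{St}
\newcommand\Torelli{\mathcal{I}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cR{\mathcal{R}}
\newcommand\cU{\mathcal{U}}
\newcommand\cY{\mathcal{Y}}
\newcommand\Heading[1]{\smallskip\noindent{\bf #1.}}

\title{A polynomial isoperimetric inequality for the Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

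\begin{document}
\maketitle

\begin{abstract}
We prove that the Torelli group of a closed surface of genus at least $4$ has a polynomial Dehn function. That is, it has a finite presentation in which every relation of length $n$ follows from polynomially many defining relations. The main geometric input is that the action on homology is affine on the product regions of the mapping class group. This forces efficient paths between elements of the Torelli group to stay within logarithmic distance of it. The same fact determines the word metric of the Torelli group up to a polynomial.
\end{abstract}

\section{Introduction}

A finite presentation of a group tells us which words are trivial, and its Dehn function tells us how many relations it takes to check this. Let $\Sigma$ be a closed orientable surface of genus $g$. Its mapping class group $\Mod_g$ is finitely presented and satisfies a quadratic isoperimetric inequality \cite{Mosher}. Much less is known about the Torelli group $\Torelli_g$, the kernel of the action
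$$\rho:\Mod_g\longrightarrow\Sp_{2g}(\Z)$$
on $H_1(\Sigma;\Z)$. It is finitely generated for $g\geq3$ \cite{Johnson} and not for $g=2$ \cite{McCulloughMiller}. Putman \cite{PutmanChoices} developed a method for extracting presentations from actions on simply connected complexes, and used it in \cite{PutmanInfinite} to give an infinite presentation of $\Torelli_g$. Recently Gaifullin \cite{Gaifullin1,Gaifullin2} proved that $H_k(\Torelli_g;\Z)$ is finitely generated for $k\leq g-2$ and for $(g,k)=(3,2)$. Ershov \cite{Ershov} found finite presentations for some partial Torelli subgroups of $\operatorname{Aut}(F_n)$. Finite presentability of $\Torelli_g$ is listed as open in \cite{Gaifullin2}.

Beyond finiteness there is a geometric difficulty. The Torelli group is exponentially distorted in $\Mod_g$ \cite{BFP,Cohen}. A disc in $\Mod_g$ that fills a loop of length $n$ in $\Torelli_g$ could reach a distance comparable to $n$ from $\Torelli_g$. Moving one relation back from that distance could cost exponentially many relations. In this paper we show that such excursions can be avoided.

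\paragraph{Statement of theorem.}
Given a finite presentation, the {\em area} of a word representing the identity is the least $k$ such that the word is freely equal to a product of $k$ conjugates of relators and their inverses. The {\em Dehn function} assigns to $n$ the largest area of such a word of length at most $n$. Whether it is bounded by a polynomial does not depend on the presentation.

\begin{theorem}[Main theorem]\label{thm:main}
For $g\geq4$, the group $\Torelli_g$ has a finite presentation whose Dehn function is bounded by a polynomial.
\end{theorem}

The proof also describes the word metric. Any three elements $a,b,c$ of $\Mod_g$ have a coarse median $\mu(a,b,c)$ (see \S\ref{sec:intervals}). The {\em interval} from $a$ to $b$ is
$$I(a,b)=\{\mu(a,b,c)\mid c\in\Mod_g\}.$$
Up to a bounded error, it is the union of the Masur--Minsky hierarchy paths from $a$ to $b$. For $f\in\Torelli_g$, let $E(f)$ be the maximum of the operator norm $\|\rho(m)\|$ over $m\in I(1,f)$. Write $|f|_{\Mod}$ and $|f|_{\Torelli}$ for the word lengths of $f$ in the two groups.

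\begin{theorem}\label{thm:metric}
For $g\geq3$ there is a constant $C$ such that every nontrivial $f\in\Torelli_g$ satisfies
$$C^{-1}\bigl(|f|_{\Mod}+E(f)\bigr)^{1/C}\ \leq\ |f|_{\Torelli}\ \leq\ C\bigl(|f|_{\Mod}+E(f)\bigr)^{C}.$$
\end{theorem}

\begin{remark}
We do not determine the degree of the polynomial in Theorem \ref{thm:main}. For $g=3$, our argument shows only that the Dehn function is polynomially bounded if the group is finitely presented.
\end{remark}

\paragraph{Examples.}
Two examples illustrate Theorem \ref{thm:metric}.

\begin{example}[Bounding pairs]
Let $c$ and $c'$ be distinct, disjoint, homologous nonseparating curves, and let $f=T_c^nT_{c'}^{-n}$. The interval $I(1,f)$ passes near $T_c^n$, so $E(f)$ grows at least linearly in $n$. Thus intervals do leave every bounded neighborhood of $\Torelli_g$, even when their endpoints are joined by a geodesic in $\Torelli_g$.
\end{example}

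\begin{example}[Conjugates]
Let $h$ be a pseudo-Anosov class such that $\rho(h)$ has an eigenvalue off the unit circle. Let $f\in\Torelli_g$ move both of the invariant laminations of $h$. The interval $I(1,h^nfh^{-n})$ passes near $h^n$, so $|h^nfh^{-n}|_{\Torelli}$ grows exponentially. This recovers the lower bound on distortion in \cite{BFP} without the Johnson homomorphism.
\end{example}

\paragraph{Comments on proof.}
If mapping classes $u$ and $v$ have disjoint supports, then
$$\rho(uv)=\rho(u)+\rho(v)-1.$$
So on a rectangle in a product region, the matrix at one corner is a signed sum of the matrices at the other three. We show that every point of $I(a,b)$ is a corner of such a rectangle whose other corners lie in $I(a,c)\cup I(c,b)$. Repeatedly halving a path of length $n$ in $\Torelli_g$ then bounds $\rho$ on the interval between its endpoints by a polynomial in $n$. As a result, loops in $\Torelli_g$ bound discs that stay within distance $O(\log n)$ of $\Torelli_g$, and these can be moved back at polynomial cost.

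This scheme is modeled on work of Gersten and Short \cite{GerstenShort} on normal subgroups of hyperbolic groups, where the logarithmic bound comes from thin triangles. The displayed identity is our substitute for hyperbolicity.

The last step needs a finite presentation, so we also construct one. For this we use the two ingredients that Gaifullin \cite{Gaifullin1} introduced for homology: the complex of homologous curves, and bounded generation of $\Sp_{2g}(\Z)$. Hatcher and Margalit \cite{HatcherMargalit} proved that this complex is connected, and Minahan \cite{Minahan} proved that it is $(g-3)$-acyclic. We need it to be simply connected, which we prove with the weight function used by these authors. We also have to control the relations among products of transvections. We do this by adapting the classical proof that $K_2$ is central (see \cite[\S5]{Milnor}).

\section{Preliminaries on curves and subsurfaces}

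From now on we write $G=\Mod_g$, $N=\Torelli_g$ and $Q=\Sp_{2g}(\Z)$, and we assume $g\geq3$.

\subsection{Projections and medians}\label{sec:intervals}

Fix a left-invariant word metric on $G$ and a complete marking of $\Sigma$. Identify each $p\in G$ with the image of this marking under $p$. A quantity is {\em bounded} if it has a bound depending only on these choices. We write $p\doteq q$ if $p$ and $q$ are a bounded distance apart.

A {\em domain} is $\Sigma$ or a connected essential subsurface other than a pair of pants, up to isotopy. If $Y$ is an annulus, then $\partial Y$ denotes its core. Each domain $Y$ has a curve graph $\cC(Y)$, with metric $d_Y$, and a projection $\pi_Y$. We write $[p,q]_Y$ for a geodesic from $\pi_Y(p)$ to $\pi_Y(q)$. A multicurve {\em crosses} $Y$ if its projection to $Y$ is nonempty. If two distinct domains are not disjoint, then the boundary of one crosses the other. We use the following facts.

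\begin{enumerate}
\item[(P1)] The graphs $\cC(Y)$ are uniformly hyperbolic and the maps $\pi_Y$ are uniformly coarsely Lipschitz. The projection of a multicurve has bounded diameter \cite{MM1,MM2}.
\item[(P2)] If $\pi_Y(p)\doteq\pi_Y(q)$ for all $Y$, then $p\doteq q$ \cite{MM2}.
\item[(P3)] There is a constant $K_1$ with the following property. If $d_Y(p,q)\geq K_1$ and $\partial Y$ crosses $Z$, then $\pi_Z(\partial Y)$ lies within $K_1$ of $[p,q]_Z$. This is the bounded geodesic image theorem \cite{MM2} when $Y\subset Z$, and Behrstock's inequality \cite{Behrstock} otherwise.
\item[(P4)] There is a symmetric map $\mu:G^3\to G$ such that, for all $Y$, the point $\pi_Y(\mu(a,b,c))$ is a bounded distance from all three sides of the triangle with vertices $\pi_Y(a),\pi_Y(b),\pi_Y(c)$ \cite{BM2}. By (P2), the map $\mu$ is coarsely Lipschitz and $\mu(a,a,b)\doteq a$.
\item[(P5)] Let $\Delta$ be a multicurve and let $G_\Delta$ be the group of mapping classes supported in $\Sigma\setminus\Delta$. Suppose that $\pi_W(p)\doteq\pi_W(\Delta)\doteq\pi_W(q)$ for all $W$ crossed by $\Delta$. Then $fp\doteq q$ for some $f\in G_\Delta$. Indeed, $p$ and $q$ lie near the set of markings containing $\Delta$ \cite[\S2]{BM1}, and $G_\Delta$ acts cocompactly on this set.
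\end{enumerate}

\subsection{The action on homology along an interval}

The key lemma is the following.

\begin{lemma}\label{lem:rectangle}
There is a constant $C$ such that for all $a,b,c\in G$ and $m\in I(a,b)$, there exist $m_0,m_1,m_2\in I(a,c)\cup I(c,b)$ with
$$\|\rho(m)\|\leq C\bigl(\|\rho(m_0)\|+\|\rho(m_1)\|+\|\rho(m_2)\|\bigr).$$
\end{lemma}

\begin{proof}
Set $m_0=\mu(a,b,c)$, $m_1=\mu(a,c,m)$ and $m_2=\mu(c,b,m)$. For every $Y$, the projections of $m,m_0,m_1,m_2$ lie a bounded distance from $[a,b]_Y$. In terms of the coordinate $s_Y(p)=d_Y(a,p)$ along this geodesic, (P1) and (P4) give
$$s_Y(m_1)\doteq\min\{s_Y(m),s_Y(m_0)\},\qquad s_Y(m_2)\doteq\max\{s_Y(m),s_Y(m_0)\}.$$
Fix a constant $K$ that is large compared with $K_1$ and with these errors, and put
$$\cY^+=\{Y\mid s_Y(m)-s_Y(m_0)>K\},\qquad \cY^-=\{Y\mid s_Y(m_0)-s_Y(m)>K\}.$$
Then
\begin{align}
\pi_Y(m)\doteq\pi_Y(m_1)\ \text{ and }\ \pi_Y(m_0)\doteq\pi_Y(m_2)&\qquad\text{if }Y\notin\cY^+,\label{eq:notplus}\\
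\pi_Y(m)\doteq\pi_Y(m_2)\ \text{ and }\ \pi_Y(m_0)\doteq\pi_Y(m_1)&\qquad\text{if }Y\notin\cY^-.\label{eq:notminus}
\end{align}

\Heading{Step 1 (each $Y\in\cY^+$ is disjoint from each $Z\in\cY^-$)}
Suppose not. Exchanging the roles of $m$ and $m_0$ if necessary, we can assume that $\partial Y$ crosses $Z$. Both $d_Y(a,m)$ and $d_Y(m_0,b)$ exceed $K_1$. By (P3), the set $\pi_Z(\partial Y)$ lies near both $[a,m]_Z$ and $[m_0,b]_Z$. Since $Z\in\cY^-$, these geodesics are at least $K$ apart, up to an error independent of $K$. This is a contradiction for large $K$.

\Heading{Step 2 (the four points lie near one product region)}
Let $V$ be the subsurface filled by the domains in $\cY^+$. Let $\Delta$ consist of the boundary curves of $V$, with isotopic curves identified. Let $\Sigma^+$ be the union of the components of $\Sigma\setminus\Delta$ that lie in $V$, and let $\Sigma^-$ be the union of the others. Any of these may be empty. By Step 1, a domain in $\cY^\pm$ either lies in $\Sigma^\pm$ or is an annulus about a curve of $\Delta$.

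Suppose that $\Delta$ crosses $W$. Then $W\notin\cY^+\cup\cY^-$. No domain in $\cY^+$ contains $W$, and $W$ is not disjoint from all of them. Hence $\partial Y$ crosses $W$ for some $Y\in\cY^+$. By (P3), the set $\pi_W(\partial Y)$ lies near $[m_0,m]_W$, which has bounded length. Also $\partial Y\cup\Delta$ is a multicurve. Using \eqref{eq:notplus}, we conclude that all four points project to $W$ within a bounded distance of $\pi_W(\Delta)$.

\Heading{Step 3 (they form a rectangle)}
By (P5), there are $f,f_0\in G_\Delta$ with $fm_1\doteq m$ and $f_0m_1\doteq m_0$. Let $u$ be the part of $f$ supported in $\Sigma^+$, and let $v$ be the part of $f_0$ supported in $\Sigma^-$. Multiply $u$ and $v$ by twists about $\Delta$ so that
$$\pi_W(um_1)\doteq\pi_W(m)\quad\text{and}\quad\pi_W(vm_1)\doteq\pi_W(m_0)$$
for each annulus $W$ about a curve of $\Delta$. We claim that
\begin{equation}\label{eq:rectangle}
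um_1\doteq m,\qquad vm_1\doteq m_0,\qquad uvm_1\doteq m_2.
\end{equation}
By (P2), it is enough to check this in each domain $W$. There are four cases.
\begin{itemize}
\item $\Delta$ crosses $W$. Since $u$ and $v$ preserve $\Delta$, Step 2 shows that all six points project near $\pi_W(\Delta)$.
\item $W$ is a nonperipheral domain in $\Sigma^+$. Then $v$ does not affect projections to $W$, and $u$ affects them as $f$ does. Since $W\notin\cY^-$, the claim follows from \eqref{eq:notminus}.
\item $W$ is a nonperipheral domain in $\Sigma^-$. The same argument applies, using \eqref{eq:notplus}.
\item $W$ is an annulus about a curve of $\Delta$. Up to a bounded error, $\cC(W)$ is a line on which $u$ and $v$ act by translations. In a coordinate $t$ on this line,
$$t(uvm_1)\doteq t(m)+t(m_0)-t(m_1)\doteq t(m_2).$$
\end{itemize}

\Heading{Step 4 (linear algebra)}
The classes $u$ and $v$ have representatives with disjoint supports. For $y\in H_1(\Sigma;\Z)$, the class $\rho(v)y-y$ is carried by the support of $v$, so $u$ fixes it. Hence $(\rho(u)-1)(\rho(v)-1)=0$, and therefore
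$$\rho(um_1)=\rho(uvm_1)-\rho(vm_1)+\rho(m_1).$$
If $p\doteq q$, then $\|\rho(p)\|$ and $\|\rho(q)\|$ differ by a bounded factor. The lemma now follows from \eqref{eq:rectangle}.
\end{proof}

\begin{corollary}\label{cor:hull}
There are constants $C$ and $\kappa$ with the following property. Let $x_0,\dots,x_n$ be elements of $G$ with $n\geq1$, such that consecutive ones differ by an element of a fixed finite set. Then
$$\|\rho(m)\|\leq Cn^\kappa\max_i\|\rho(x_i)\|\qquad\text{for all }m\in I(x_0,x_n).$$
\end{corollary}

\begin{proof}
For $n=1$ this holds because $I(x_0,x_1)$ has bounded diameter. In general, apply Lemma \ref{lem:rectangle} with $c=x_{\lfloor n/2\rfloor}$. Halving the path costs a fixed factor, and $\lceil\log_2n\rceil$ halvings reduce us to the case $n=1$.
\end{proof}

\subsection{Cutting cobordisms}

This subsection and the next are needed only to construct a finite presentation.

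\begin{definition}
A {\em cobordism} is a compact connected orientable surface $P$ whose boundary components are divided into {\em inputs} and {\em outputs}, with at least one of each. A {\em cut} is an isotopy class of multicurves $u$ dividing $P$ into an {\em input side} and an {\em output side}, subject to two conditions:
\begin{itemize}
\item every curve of $u$ has one side on its left and the other on its right;
\item the input side contains all inputs and each of its components contains one, and likewise for the output side.
\end{itemize}
Curves of $u$ may be parallel to $\partial P$. We order cuts by inclusion of their input sides. Let $D_k(P)$ be the poset of cuts with fewer than $k$ curves.
\end{definition}

Mark one point on each output. An {\em output arc} is an embedded arc joining two distinct marked points. Let $\cA(P)$ be the complex whose simplices are systems of output arcs with disjoint interiors and connected complement. We define {\em input arcs} similarly.

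\begin{lemma}\label{lem:arcs}
Let $P$ have genus $h$ and $q\geq2$ outputs. Then $\cA(P)$ is connected if $2h+q\geq3$, and simply connected if $2h+q\geq4$.
\end{lemma}

\begin{proof}
We use a theorem of Harer \cite[Theorem 1.4]{Harer} (see also \cite[\S4]{Wahl}). Take two disjoint nonempty finite sets of boundary points on a surface of genus $h$, together meeting $q$ boundary components. Then the complex of nonseparating systems of arcs from the first set to the second is $(2h+q-3)$-connected.

In particular, the subcomplex $\cA_1$ of arcs starting on the first output is $(2h+q-3)$-connected. Cutting along an arc not in $\cA_1$ shows that its link in $\cA_1$ is $(2h+q-4)$-connected. An edge with no vertex in $\cA_1$ also has nonempty link in $\cA_1$. So every vertex is adjacent to $\cA_1$, and if $2h+q\geq4$, every loop can be pushed into $\cA_1$.
\end{proof}

\begin{lemma}\label{lem:cuts}
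Let $P$ be a cobordism of genus $h$.
\begin{enumerate}
\item If $P$ has $q\geq2$ outputs (or $q\geq2$ inputs), then $D_q(P)$ is nonempty. It is connected if $2h+q\geq3$.
\item If $P$ has $r\geq2$ inputs and $r$ outputs and $h+r\geq4$, then $D_r(P)$ is simply connected.
\end{enumerate}
\end{lemma}

\begin{proof}
For an output arc $\beta$, let $u_\beta$ be the frontier of a neighborhood of the union of $\beta$ and the outputs. This is a cut with $q-1$ curves. If $u\in D_q(P)$, then some component of its output side contains two outputs. Hence $u\leq u_\beta$ for some $\beta$.

Let $\{\beta,\beta'\}$ be an edge of $\cA(P)$, and consider a neighborhood of the union of both arcs and the outputs. If the arcs join different pairs of outputs, then its frontier has $q-2$ curves. Otherwise it has $q$ curves, and we can join two of them by a band in the connected complement. In both cases $u_\beta$ and $u_{\beta'}$ have a common lower bound in $D_q(P)$. Conclusion 1 now follows from Lemma \ref{lem:arcs}.

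For conclusion 2, write $D=D_r(P)$. For a simplex $\tau$ of $\cA(P)$, let $D_\tau\subset D$ consist of the cuts with $\tau$ on the output side. These are the cuts with fewer than $r$ curves of the cobordism $P_\tau$ obtained by removing a neighborhood of $\tau$ and the outputs. This cobordism has $r$ inputs, so $D_\tau$ is nonempty. If $\tau$ is an edge, then $P_\tau$ has genus at least $h-1$, so $D_\tau$ is connected by conclusion 1.

Send an edge $\tau=\{\beta,\beta'\}$ to the path $u_\beta\geq w\leq u_{\beta'}$ for some $w\in D_\tau$. Since $D_\tau$ is connected, the homotopy class of this path does not depend on $w$. For a triangle we can use the same $w$ on all three edges. We thus get a homomorphism $\pi_1(\cA(P))\to\pi_1(D)$. Its source is trivial by Lemma \ref{lem:arcs}, so it remains to show that it is onto.

Every cut in $D$ lies below some $u_\beta$. By symmetry it also lies above the cut $u_\alpha$ defined by some input arc $\alpha$. So every loop in $D$ is homotopic to a concatenation of paths $u_\beta\geq u_\alpha\leq u_{\beta'}$. Here $\beta$ and $\beta'$ lie in the cobordism obtained by cutting along $\alpha$, which has genus $h$ and $r$ outputs. By Lemma \ref{lem:arcs} they are joined by an edge path in its arc complex. Using $w=u_\alpha$ on every edge, we see that this edge path maps to our path up to homotopy.
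\end{proof}

\subsection{The complex of homologous curves}

Fix a primitive class $x\in H_1(\Sigma;\Z)$. Let $\cC_x$ be the simplicial complex whose simplices are sets of disjoint oriented curves in the class $x$.

\begin{proposition}\label{prop:homologous}
For $g\geq4$, the complex $\cC_x$ is simply connected.
\end{proposition}

\begin{proof}
We use the complex of cycles $\cB_x$ of Bestvina, Bux and Margalit \cite{BBM}, as described in \cite{HatcherMargalit}. Its points are the positive real combinations $\sum k_cc$ of disjoint oriented curves that represent $x$ and are {\em reduced}, meaning that no nonempty subset of the curves is the oriented boundary of a subsurface. It is a contractible complex of convex polytopes.

The cell of a multicurve $M$ has dimension one less than the number of {\em pieces}, that is, components of $\Sigma\setminus M$. Each piece is a cobordism, with oriented boundary equal to its outputs minus its inputs. The {\em weight} $\omega=\sum k_c$ is affine on cells and is a positive integer on vertices.

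Let $X_w$ be the union of the cells on which $\omega\leq w$. Then $X_1=\cC_x$. It is enough to show that $X_{w-1}\to X_w$ is a bijection on $\pi_0$ and $\pi_1$ for all $w\geq2$.

The {\em top face} of a cell is the face on which $\omega$ is maximal. It is {\em level}, meaning that $\omega$ is constant on it. Consider a level cell $\sigma$ of weight $w$, with multicurve $M$ and pieces $P_1,\dots,P_k$. Each $P_i$ has equally many inputs and outputs, say $r_i$. Some $r_i$ is at least $2$, since otherwise all curves of $M$ are homologous and $w=1$. Let $L_\sigma$ be the link of $\sigma$ in the union of the cells with top face $\sigma$.

\Heading{Step 1 (we have $L_\sigma\simeq D_{r_1}(P_1)*\cdots*D_{r_k}(P_k)$)}
One moves away from an interior point of $\sigma$ by adding the boundary of a small step function $\varphi$ on $\Sigma\setminus M$. Consider all $\varphi$ for which every resulting piece has an input and an output. Take them modulo positive scalars and modulo functions that are constant on each $P_i$. They form a polyhedral complex $K$, with one cell for each multicurve $M'\supsetneq M$ that arises. This complex contains the link of $\sigma$. It may be larger, since $M'$ need not be reduced.

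On $P_i$, the function $\varphi$ is, up to a constant, a unique positive combination of the indicator functions of its nested superlevel sets. The boundary of such an indicator function is a cut $u$ minus the inputs. So $K$ is subdivided by the join of the posets of cuts of the $P_i$, with the two boundary cuts omitted. The derivative of $\omega$ in the direction of $u$ is $|u|-r_i$. Hence the open subset of $K$ on which the derivative is negative deformation retracts to the join in question.

This open subset also deformation retracts to the union of the closed cells of $K$ that it contains. For such a cell, $M'$ is reduced, since a subset of $M'$ bounding a subsurface would give a direction in which $\omega$ increases. So this union is $L_\sigma$.

\Heading{Step 2 (attaching cells)}
We build $X_w$ from $X_{w-1}$ one level cell $\sigma$ at a time, faces first, adding all cells with top face $\sigma$. Up to homotopy this cones off $\partial\sigma*L_\sigma$. By Step 1 and Lemma \ref{lem:cuts}, this space is simply connected in the following cases.
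\begin{itemize}
\item $\sigma$ is a vertex. Its one piece has $r\geq2$ and genus $g-r$, so $L_\sigma$ is simply connected.
\item $\sigma$ has dimension at least $2$, since $L_\sigma$ is nonempty.
\item $\sigma$ is an edge and $L_\sigma$ is connected. This holds if $r_1,r_2\geq2$. It also holds if $r_2=1$ and $P_1$ is not a four-holed sphere.
\end{itemize}
Call the remaining edges {\em bad}. For a bad edge $\sigma$, the piece $P_1$ is a four-holed sphere, and $P_2$ has genus $g-2\geq2$ with one input and one output. Choose a curve $c$ cutting $P_2$ into two cobordisms of positive genus, each with one input and one output. Then $M\cup c$ defines a level triangle $\tau$. In its other two edges the four-holed sphere has absorbed some genus, so $\sigma$ is the only bad edge of $\tau$.

A cell with top face $\sigma$ or $\tau$ can have extra curves only in $P_1$. So adding $c$ is a bijection from the cells with top face $\sigma$ to those with top face $\tau$, and it sends each cell to one having it as a facet. Attach first the vertices and the edges that are not bad. Then attach, for each bad $\sigma$, these matched pairs of cells in order of dimension. Each pair is an elementary expansion, so the homotopy type does not change. Finally attach the remaining cells. No step changes $\pi_0$ or $\pi_1$.
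\end{proof}

\section{Proof of the main theorem}

The proof has two parts. In \S\S\ref{sec:tame}--\ref{sec:finite} we assume $g\geq4$ and show that $N$ is finitely presented. In \S\ref{sec:transport} we bound the cost of moving a relation of $G$ back to $N$, and in \S\ref{sec:filling} we combine this with Corollary \ref{cor:hull}.

Fix a finite generating set $S_N$ of $N$ \cite{Johnson}. Let $F$ be the free group on $S_N$, and let $\cR$ be the kernel of $F\to N$. For each $\gamma\in G$, choose an endomorphism $\phi_\gamma$ of $F$ that lifts $y\mapsto\gamma y\gamma^{-1}$. For $\gamma\in S_N^{\pm1}$, take $\phi_\gamma$ to be conjugation in $F$. A {\em word} is a finite sequence $w=\gamma_1\cdots\gamma_k$ of elements of $G$, and we set $\phi_w=\phi_{\gamma_1}\circ\cdots\circ\phi_{\gamma_k}$.

\subsection{Tame families of words}\label{sec:tame}

\begin{definition}
A subset of $\cR$ is {\em small} if it lies in the normal closure in $F$ of a finite subset of $\cR$. A family $\mathbf u$ of words is {\em tame} if $\bigcup_{u\in\mathbf u}\phi_u(A)$ is small for every finite $A\subset\cR$.
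\end{definition}

For a normal subgroup $B\lhd F$, write $w\equiv_Bw'$ if $\phi_w$ and $\phi_{w'}$ induce the same homomorphism $F\to F/B$. Write $w\sim_Bw'$ if these homomorphisms are conjugate. Both are equivalence relations, and both are preserved by appending a word on the right. Products and finite unions of tame families are tame. If $B$ is small and every word of a family is $\sim_B$-equivalent to a word of one tame family, then the family is tame.

\begin{lemma}[Substitution]\label{lem:substitution}
Let $\mathbf u$ be a tame family, and consider finitely many pairs of words $(r,r')$ with $r=r'$ in $G$. There is a small normal subgroup $B$ such that
$$urv\equiv_Bur'v$$
for all of these pairs, all $u\in\mathbf u$, and all words $v$. If we assume only that $\rho(r)=\rho(r')$, the same holds with $\sim_B$.
\end{lemma}

\begin{proof}
The finitely many elements $\phi_r(y)^{-1}\phi_{r'}(y)$ with $y\in S_N$ lie in $\cR$. Take $B$ to contain their images under all the $\phi_u$. If only $\rho(r)=\rho(r')$, write $r=nr'$ in $G$ with $n\in F$. Then $\phi_{unr'v}$ is $\phi_{ur'v}$ followed by conjugation by $\phi_u(n)$.
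\end{proof}

The point of this lemma is that one small $B$ allows arbitrarily many substitutions, provided that all of the prefixes $u$ come from one tame family.

\begin{definition}
A finitely generated subgroup $\Lambda\leq Q$ is {\em tame} if, for every finite set $S\subset\rho^{-1}(\Lambda)$, the family of all words over $S$ is tame.
\end{definition}

It is enough to check this for one set $S$ whose image generates $\Lambda$ as a monoid. Indeed, by Lemma \ref{lem:substitution} we can rewrite a word over any other finite set as a word over $S$, one letter at a time from left to right. In particular, the trivial group is tame, as is every finitely generated subgroup of a tame group. Applying Lemma \ref{lem:substitution} to a finite monoid presentation gives the following.

\begin{corollary}\label{cor:rewrite}
Let $\Lambda$ be tame and finitely presented, let $S\subset\rho^{-1}(\Lambda)$ be finite, and let $\mathbf u$ be a tame family. There is a small normal subgroup $B$ such that $uwv\sim_Buw'v$ whenever $u\in\mathbf u$ and $w,w'$ are words over $S$ with $\rho(w)=\rho(w')$.
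\end{corollary}

\subsection{Unipotent subgroups are tame}

For a primitive class $x$, let $t_x\in Q$ be the image of the Dehn twist about a curve in the class $x$.

\begin{lemma}\label{lem:transvection}
The group $\langle t_x\rangle$ is tame.
\end{lemma}

\begin{proof}
Let $\Gamma=\rho^{-1}\langle t_x\rangle$, and let $\chi:\Gamma\to\Z$ be the projection, with kernel $N$. The group $\Gamma$ acts on $\cC_x$. An element of $N$ that preserves a multicurve fixes each of its curves \cite{Ivanov}. So if $c$ is a vertex of a simplex $\sigma$, then $\Gamma_\sigma=N_\sigma\times\langle T_c\rangle$, and $\chi$ is the projection to the second factor.

By Proposition \ref{prop:homologous}, the Borel construction of this action has fundamental group $\Gamma$. Up to homotopy it is a CW complex built, in order of dimension, from one piece $D^p\times K(N_\sigma,1)\times S^1$ for each orbit of $p$-simplices \cite[\S6.1]{Geoghegan}. Attaching maps take compact sets to compact sets. So this complex is a directed union of finite connected subcomplexes $Z_i$, each built from finitely many pieces $D^p\times K\times S^1$ with $K$ a finite subcomplex of $K(N_\sigma,1)$.

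The infinite cyclic cover of $Z_i$ determined by $\chi$ is built from finitely many pieces $D^p\times K\times\mathbb R$. It therefore has the homotopy type of a finite complex. Thus $\Gamma$ is a direct limit of groups $\Gamma_i$ in which the kernels $N_i$ of $\chi$ are finitely presented.

Let $T$ be a twist in the class $x$, and let $A\subset\cR$ be finite. For large $i$ we can lift $T$ to $\tilde T\in\Gamma_i$, and lift $F\to N$ to $\theta:F\to N_i$, in such a way that
$$\theta(A)=1\quad\text{and}\quad\theta(\phi_{T^{\pm1}}(y))=\tilde T^{\pm1}\theta(y)\tilde T^{\mp1}\quad(y\in S_N).$$
Then $\phi_w(A)\subset\ker\theta$ for every word $w$ over $\{T,T^{-1}\}$. Since $N_i$ is finitely presented, there is a finite set $A'\subset\cR$ such that the quotient map $F\to F/\langle\!\langle A'\rangle\!\rangle$ factors through $\theta$. So $\ker\theta$ is small.
\end{proof}

\begin{lemma}\label{lem:unipotent}
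Every unipotent subgroup of $Q$ is tame.
\end{lemma}

\begin{proof}
We first show that if $\Lambda$ and $\langle t\rangle$ are tame and $t$ normalizes $\Lambda$, then $\Lambda\langle t\rangle$ is tame. Let $S$ be a finite set of lifts of monoid generators of $\Lambda$, and let $T$ lift $t$. The words $T^au$, with $a\in\Z$ and $u$ a word over $S$, form a tame family.

We can put any word over $S\cup\{T^{\pm1}\}$ into this form by reading it from left to right. When we meet a letter $T^{\pm1}$, we move it to the left by substitutions $sT^{\pm1}\to T^{\pm1}u_s^{\pm}$, where $u_s^\pm$ is a fixed word over $S$, and cancel if possible. Every substitution has a prefix of the form $T^au$. So Lemma \ref{lem:substitution} proves the claim.

A long root element of $Q$ is a transvection. A short root element is a product $t_{a+b}t_a^{-1}t_b^{-1}$ of commuting transvections. By Lemma \ref{lem:transvection} and the claim, all conjugates of root subgroups are tame. Every unipotent subgroup is conjugate in $Q$ into the group generated by the positive root subgroups. That group has a subnormal series whose successive quotients are generated by root elements, so the claim finishes the proof.
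\end{proof}

\subsection{A finite presentation}\label{sec:finite}

Let $\Sigma'\subset\Sigma$ be a subsurface of genus $g-1$ with one boundary component. Choose a symplectic basis whose first $g-1$ pairs span $H_1(\Sigma';\Z)$. For each root $\alpha$ of the root system $C_g$, choose a lift $y_\alpha\in G$ of the root element $x_\alpha(1)$. When $\alpha\in C_{g-1}$, choose it to be supported in $\Sigma'$.

An {\em $m$-word} is a word $y_{\alpha_1}^{a_1}\cdots y_{\alpha_m}^{a_m}$ with $a_i\in\Z$, written out in the letters $y_\alpha^{\pm1}$. By Lemma \ref{lem:unipotent}, the $m$-words form a tame family for each $m$. We need three known results.
\begin{itemize}
\item (Tavgen \cite{Tavgen}) There is an $m$ such that every element of $Q$ is the image of an $m$-word.
\item (Stein \cite[Theorem 3.1]{Stein}) Let $R$ be a commutative ring of stable rank at most $2$, and let $g\geq4$. Then the kernel of $\St(C_g,R)\to\Sp_{2g}(R)$ lies in the image of $\St(C_{g-1},R)$. Here $\St$ is the Steinberg group.
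\item (Gaifullin \cite{Gaifullin1}) For $g\geq4$, the group $H_2(N;\Z)$ is finitely generated.
\end{itemize}
For $B\lhd F$, let $\widehat B$ be the preimage of the center of $F/B$. It grows when $B$ does. In what follows, $B$ is a small normal subgroup that we enlarge finitely many times.

\begin{lemma}\label{lem:loops}
For each $m$ there is a small normal subgroup $B$ such that every $m$-word $w$ with $\rho(w)=1$ satisfies $w\sim_{\widehat B}\emptyset$, where $\emptyset$ is the empty word.
\end{lemma}

\begin{proof}
There are finitely many sequences of roots $\alpha_1,\dots,\alpha_m$, so we may fix one. Let $(w_j)_{j\in J}$ be the family of all $m$-words with this sequence and with $\rho(w_j)=1$.

\Heading{Step 1 (moving the words into $\Sigma'$)}
The ring $R=\Z^J$ has stable rank $2$. The exponents of the $w_j$ define an element of $\St(C_g,R)$ that is trivial in $\Sp_{2g}(R)$. By Stein's theorem, finitely many applications of the Steinberg relations convert it into a product of generators of $\St(C_{g-1},R)$.

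Evaluate this derivation at $j$. For some $m'$ independent of $j$, it converts $w_j$ into a word $w_j'$ supported in $\Sigma'$, passing only through $m'$-words. Each step replaces a subword by another with the same image in $Q$, and both subwords use only roots from one positive system. By Lemma \ref{lem:unipotent} and Corollary \ref{cor:rewrite}, we have $w_j\sim_Bw_j'$ for a small $B$.

The word $w_j'$ represents an element of the Torelli group of $\Sigma'$, which is finitely generated since $g-1\geq3$ \cite{Johnson}. Choose a word $n_j$ over a fixed finite generating set of that group such that $k_j=n_jw_j'$ is trivial in $G$. By Corollary \ref{cor:rewrite} for the trivial group, we can assume that $k_j\sim_Bw_j$. The $k_j$ are words over one finite set of classes supported in $\Sigma'$, and their prefixes form a tame family.

\Heading{Step 2 (the $k_j$ are central)}
We claim that for each $\gamma\in G$ there is a small $B$ with $k_j\gamma\equiv_B\gamma k_j$ for all $j$. By Lemma \ref{lem:substitution}, the elements $\gamma$ with this property are closed under products.

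Let $a$ and $b$ be curves in $\Sigma\setminus\Sigma'$ that meet once. Let $G_a$ be the stabilizer of $a$ with an orientation. Let $\cU_a$ be the kernel of the map $G_a\to\Mod_{g-1}$ obtained by cutting along $a$ and capping off. This is an extension of a two-strand pure surface braid group by $\langle T_a\rangle$, so it is finitely presented. It is normalized by $\Mod(\Sigma')$, and its image in $Q$ is unipotent. Define $\cU_b$ in the same way.

We have $G_a=\cU_a\Mod(\Sigma')$, and $G$ is generated by $G_a$ and $T_b$. So $\langle\cU_a,\cU_b\rangle$ is normal in $G$. It contains $T_a$, so it equals $G$. By symmetry it is thus enough to prove the claim for $\gamma\in\cU_a$.

Let $S_a$ be a finite set of monoid generators of $\cU_a$ that contains $\gamma$. In the word $k_j\gamma$, move the letters $s$ of $k_j$ to the right, starting with the last one. Use substitutions $sp\to p_ss$ that hold in $G$, where $p\in S_a$ and $p_s$ is a fixed word over $S_a$. Each substitution has as its prefix a prefix of $k_j$ followed by a word over $S_a$. These prefixes form a tame family.

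We obtain $k_j\gamma\equiv_Bp_jk_j$, where $p_j$ is a word over $S_a$. Since $k_j=1$ in $G$, we have $p_j=\gamma$ in $\cU_a$. The finitely many relations of $\cU_a$ convert $p_j$ to $\gamma$, again with tame prefixes. This proves the claim.

\Heading{Step 3 (conclusion)}
Apply the claim to each $y\in S_N$. It says that in $F/B$, the element $y^{-1}\phi_{k_j}(y)$ commutes with the image of $\phi_{k_j}$. We can cancel $k_j$ against its formal inverse by substitutions whose prefixes are prefixes of $k_j$. So after enlarging $B$, that image is all of $F/B$. Thus $y^{-1}\phi_{k_j}(y)\in\widehat B$, that is, $k_j\equiv_{\widehat B}\emptyset$.
\end{proof}

\begin{proposition}\label{prop:finite}
For $g\geq4$, the group $N$ is finitely presented.
\end{proposition}

\begin{proof}
Using Tavgen's theorem, choose for each $q\in Q$ an $m$-word $\eta_q$ with image $q$, taking $\eta_1$ empty. Let $S$ be a finite set of monoid generators of $G$ containing $S_N^{\pm1}$. For $s\in S$, put $s'=\eta_{\rho(s)}$.

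Let $q\in Q$ and $p=q\rho(s)$. By Lemma \ref{lem:substitution} and Corollary \ref{cor:rewrite},
$$\eta_qs\ \sim_B\ \eta_qs'\ \sim_B\ (\eta_qs'\eta_p^{-1})\,\eta_p$$
for a small $B$ independent of $q$ and $s$. The word in parentheses is a $3m$-word with trivial image. So Lemma \ref{lem:loops} gives $\eta_qs\sim_{\widehat B}\eta_p$. By induction on length, every word $w$ over $S$ satisfies $w\sim_{\widehat B}\eta_{\rho(w)}$.

Choose a finite monoid presentation of $G$ on $S$ with relations of the form $r=1$. Let $A\subset\cR$ be the finite set of elements $y^{-1}\phi_r(y)$, where $y\in S_N$ and $r$ is a relator. Enlarge $B$ so that it contains all $\phi_{\eta_q}(A)$. Then $\phi_w(A)\subset\widehat B$ for every word $w$ over $S$. Hence any two words over $S$ that are equal in $G$ are $\equiv_{\widehat B}$-equivalent. In particular, conjugation by an element of $\cR$ is trivial on $F/\widehat B$. This says that
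$$[[\cR,F],F]\subset B.$$

By Hopf's formula and Gaifullin's theorem, $\cR/[\cR,F]$ is finitely generated. So $\cR=B'[\cR,F]$ for a small normal subgroup $B'$. Substituting this equation into itself gives $\cR=B'[[\cR,F],F]\subset B'B$. Thus $\cR$ is small.
\end{proof}

\subsection{Moving relations back to the Torelli group}\label{sec:transport}

In this subsection we assume only that $g\geq3$ and that $N$ is finitely presented, say with relators $A\subset\cR$. Areas are measured in this presentation.

Choose a finite set $S_Q\subset G$, closed under inverses, whose image generates $Q$. Choose a finite set $R_Q$ of words over $S_Q$, including the words $ss^{-1}$, that presents $Q$ as a monoid. For $r\in R_Q$, choose $n_r\in F$ equal to $r$ in $G$, with $n_{ss^{-1}}=1$. Then $G$ has a presentation with generators $S_N\cup S_Q$ and relations
\begin{equation}\label{eq:presentation}
a=1\ \ (a\in A),\qquad sy=\phi_s(y)s\ \ (s\in S_Q,\ y\in S_N),\qquad r=n_r\ \ (r\in R_Q).
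\end{equation}

Let $X$ be the Cayley $2$-complex of $Q$, with edges $(q,s)$ and $2$-cells $(q,r)$. A word over $S_Q$ is a path in $X$ starting at $1$. A {\em move} replaces $w_1rw_2$ by $w_1w_2$. It has a {\em cell} $(\rho(w_1),r)$ and a {\em label} $\phi_{w_1}(n_r)\in F$. We also allow the reverse move, with the negative cell and the inverse label. For a sequence of moves $h$ from $w$ to $w'$, let $c(h)$ be the sum of its cells and let $\nu(h)$ be the product of its labels. Then $\partial c(h)=w-w'$, and $w=\nu(h)w'$ in $G$.

We use three facts about $Q$.
\begin{enumerate}
\item[(Q1)] The word length satisfies $|q|=O(1+\log\|q\|)$. This is the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR}.
\item[(Q2)] Two words of length at most $L$ with the same image are joined by a sequence of moves through words of length $O(L)$. Indeed, $Q$ has quadratic Dehn function for $g\geq3$ \cite{LY}. So its asymptotic cones are simply connected \cite{Papasoglu}, and hence its filling length function is linear \cite{Riley}. Deleting repetitions, we can assume that there are $e^{O(L)}$ moves.
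\item[(Q3)] Fix finitely many generators of the $\Z[Q]$-module of $2$-cycles in $X$. Every $2$-cycle of mass $e^{O(L)}$ in a ball of radius $O(L)$ about $1$ is a signed sum of $e^{O(L)}$ translates of these generators by elements of length $O(L)$.
\end{enumerate}
To see (Q3), recall that Leuzinger \cite{Leuzinger} constructs a $Q$-equivariant retraction of Siegel space onto a cocompact subspace. At distance $t$ from this subspace, the retraction moves points by $O(1+t)$ and has local Lipschitz constant $e^{O(1+t)}$. Cone the cycle off along geodesics in Siegel space, retract the cone, and approximate the result by a cellular chain. By (Q1), this chain is supported on elements of word length $O(L)$.

Choose geodesic words $\sigma_q$ for the elements $q\in Q$, forming a set closed under taking prefixes. For an edge $e=(q,s)$ ending at $p$, use (Q2) to choose a sequence of moves $h_e$ from $\sigma_qs$ to $\sigma_p$. If these words are equal, take $h_e$ to be empty. Put $\nu_e=\nu(h_e)$. This element of $F$ has length $e^{O(1+|q|)}$. For a word $w$, let $\nu_w$ be the product of the $\nu_e$ along the path $w$. In particular $\nu_{\sigma_q}=1$.

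Fix $L\geq1$. For $y,y'\in F$, write $y\approx y'$ if $y^{-1}y'$ lies in $\cR$ and has area $e^{O(L)}$. If $w$ has length $O(L)$, then $\phi_w$ multiplies lengths and areas by at most $e^{O(L)}$. We may combine $e^{O(L)}$ relations $\approx$ as long as their constants are uniform. All constants below are independent of $L$.

\begin{lemma}\label{lem:transport}
Let $e=(q,s)$ be an edge ending at $p$, and let $f=(q,r)$ be a $2$-cell, with $|q|\leq L$. Then
$$\phi_{\sigma_qs}(y)\approx\nu_e\,\phi_{\sigma_p}(y)\,\nu_e^{-1}\quad(y\in S_N)\qquad\text{and}\qquad\nu_{\sigma_qr}\approx\phi_{\sigma_q}(n_r).$$
\end{lemma}

\begin{proof}
Throughout, words and elements of $Q$ have length $O(L)$. Sequences of moves and elements of $F$ have length $e^{O(L)}$.

For a generator $y$, the relation $\phi_r(y)=n_ryn_r^{-1}$ has bounded area. Apply it to each letter of $\phi_{w_2}(y)$, and then apply $\phi_{w_1}$. Doing this for each move of a sequence $h$ from $w$ to $w'$ gives
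\begin{equation}\label{eq:coherent}
\phi_w(y)\approx\nu(h)\,\phi_{w'}(y)\,\nu(h)^{-1}\qquad(y\in F).
\end{equation}
This proves the first assertion. Applying it along a path, we get
\begin{equation}\label{eq:path}
\phi_w(y)\approx\nu_w\,\phi_{\sigma_{\rho(w)}}(y)\,\nu_w^{-1}.
\end{equation}

For a $2$-cell $f=(q,r)$, put $z_f=\phi_{\sigma_q}(n_r)^{-1}\nu_{\sigma_qr}\in\cR$. We must show that $z_f\approx1$. Compare \eqref{eq:coherent} and \eqref{eq:path} for the word $\sigma_qr$. They show that $z_f$ commutes with $\phi_{\sigma_q}(y)$ up to $\approx$. Also $y\approx\phi_{\sigma_q}(\phi_{\sigma_q^{-1}}(y))$ by \eqref{eq:coherent}. Hence $z_fy\approx yz_f$ for all $y$. For a $2$-chain $c=\sum c_ff$ of mass $e^{O(L)}$, the product
$$Z(c)=\prod_fz_f^{c_f}$$
is therefore independent of the order of its factors up to $\approx$, and it is additive in $c$ up to $\approx$.

Consider a move from $w=w_1rw_2$ to $w'=w_1w_2$, with cell $f=(q,r)$. By \eqref{eq:path},
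$$\nu_w=\nu_{w_1}\,\phi_{\sigma_q}(n_r)\,z_f\,\nu_{w_1}^{-1}\,\nu_{w'}\approx z_f\,\phi_{w_1}(n_r)\,\nu_{w'}.$$
So any sequence of moves $h$ from $w$ to $w'$ satisfies
\begin{equation}\label{eq:stokes}
\nu_w\approx Z(c(h))\,\nu(h)\,\nu_{w'}.
\end{equation}
Taking $h=h_e$, we find that $Z(c(h_e))\approx1$.

For each $2$-cell $f=(q,r)$, the chain
$$\zeta_f=f-\sum_{e\in\partial f}c(h_e)$$
is a $2$-cycle, and we have just seen that $z_f\approx Z(\zeta_f)$. This cycle comes from a closed sequence of moves: pass from $\sigma_qr$ to $\sigma_q$ by one move, and return using the $h_e$. Every $2$-cycle $\sum c_ff$ equals $\sum c_f\zeta_f$. Since $Q$ is of type $F_\infty$, we can thus take the generators in (Q3) to be $c(h_1),\dots,c(h_k)$ for finitely many closed sequences $h_i$.

Each $\nu(h_i)$ is a fixed element of $\cR$. Prefixing $\sigma_{q'}$ to all the words of $h_i$ gives a closed sequence with chain $q'\cdot c(h_i)$ and label $\phi_{\sigma_{q'}}(\nu(h_i))\approx1$. By \eqref{eq:stokes}, we have $Z(q'\cdot c(h_i))\approx1$. Now (Q3) shows that $Z(\zeta_f)\approx1$, as required.
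\end{proof}

Give each edge of the Cayley graph of $G$ a label in $F$ as follows. Let $\gamma\in G$ and $q=\rho(\gamma)$. The edge $(\gamma,s)$ with $s\in S_Q$ gets the label $\nu_{(q,s)}$, and the edge $(\gamma,y)$ with $y\in S_N$ gets the label $\phi_{\sigma_q}(y)$. In both cases the label represents
$$\sigma_{\rho(\gamma)}\cdot\gamma^{-1}\gamma'\cdot\sigma_{\rho(\gamma')}^{-1},$$
where $\gamma'$ is the other end of the edge. Edges with $\gamma\in N$ and $y\in S_N$ keep their original labels.

\begin{corollary}\label{cor:push}
Suppose that $w\in\cR$ bounds a van Kampen diagram over \eqref{eq:presentation} with $k$ faces, based at $1\in G$, all of whose vertices $\gamma$ satisfy $|\rho(\gamma)|\leq L$. Then $w$ has area at most $k\,e^{O(L)}$ in $N$.
\end{corollary}

\begin{proof}
Relabel the edges of the diagram as above. The boundary word does not change. A face of the first type in \eqref{eq:presentation} now reads $\phi_{\sigma_q}(a)$, which has area $e^{O(L)}$. Faces of the second and third types now read the two relations of Lemma \ref{lem:transport}.
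\end{proof}

\subsection{Filling loops}\label{sec:filling}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:finite}, the results of \S\ref{sec:transport} apply. Let $w\in\cR$ have length $n\geq2$, and let $1=x_0,x_1,\dots,x_n=1$ be the elements of $N$ along it. Following Bowditch \cite{Bowditch}, we fill this loop in $G$ using medians. For $0\leq i\leq j\leq n$, set
$$m_{ij}=\mu(1,x_i,x_j).$$
By (P4), neighboring points of this triangular array are a bounded distance apart. Moreover $m_{ii}\doteq x_i$ and $m_{0j}\doteq m_{in}\doteq1$. Replace these boundary points by $x_i$ and $1$. Join neighboring points by paths of bounded length, using the letters of $w$ along the diagonal. Then fill each small square or triangle by a diagram of bounded size.

The result is a van Kampen diagram for $w$ with $O(n^2)$ faces. Each of its vertices lies a bounded distance from some $I(x_0,x_i)$. Since $\rho(x_j)=1$ for all $j$, Corollary \ref{cor:hull} shows that $\|\rho(\gamma)\|=O(n^\kappa)$ at every vertex $\gamma$. By (Q1), we can apply Corollary \ref{cor:push} with $L=O(\log n)$. So the area of $w$ is at most $O(n^2)\,e^{O(\log n)}$, which is bounded by a polynomial in $n$.
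\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:metric}]
Clearly $|f|_{\Mod}=O(|f|_{\Torelli})$. Applying Corollary \ref{cor:hull} to a geodesic in $N$ gives $E(f)=O(|f|_{\Torelli}^\kappa)$. This proves the lower bound.

For the upper bound, take a geodesic $y_0,\dots,y_k$ from $1$ to $f$ in $G$. The points $\mu(1,f,y_i)$ give a path of length $O(|f|_{\Mod})$ from $1$ to $f$ that stays near $I(1,f)$. By (Q1), its vertices satisfy $|\rho(\gamma)|=O(1+\log E(f))$. The labels defined before Corollary \ref{cor:push} do not use a presentation of $N$, so they are available for all $g\geq3$. Along our path each label has length bounded by a polynomial in $E(f)$, and their product represents $f$.
\end{proof}

\end{document}
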